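# Absence of eigenvalues for Thue–Morse and palindromic Schrödinger operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Thue–Morse Hamiltonian has purely singular continuous spectrum for every sequence in the subshift and every non-zero coupling. The proof rewrites its transfer matrices as those of a tame non-primitive substitution with one expanding letter and one bounded letter. It applies to an infinite family of Morse substitutions and to arbitrary pairs of matrices in $\mathrm{SL}_2(\mathbb C)$.

We then show that the absence of eigenvalues, which Hof, Knill and Simon derived from palindromes for generic sequences, holds almost surely for every palindromic minimal substitution, primitive or not. The same is true for all Arnoux–Rauzy subshifts and for all symmetric interval exchanges satisfying Keane's condition.

## 1. Preliminaries

### 1.1. Outline

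Let $X\subset\mathcal A^{\mathbb Z}$ be a subshift and let $v\colon\mathcal A\to\mathbb R$. This paper concerns the eigenvalue problem for the operators
$$(H_\omega\psi)(j)=\psi(j+1)+\psi(j-1)+v(\omega_j)\psi(j),\qquad \omega\in X,$$
on $\ell^2(\mathbb Z)$. Eigenvalues can be excluded in three senses: generically (on a dense $G_\delta$ subset of $X$), almost surely, or uniformly (for every $\omega$).

Uniform results are known for Sturmian subshifts [7] and for the period doubling subshift [5]. For the Thue–Morse substitution $a\mapsto ab$, $b\mapsto ba$, Delyon and Peyrière treated the fixed point [12], and Hof, Knill and Simon proved the generic statement [16]. Damanik's survey [6, Section 6] records both the almost sure and the uniform statement as open, and we know of no later proof of either. Section 2 proves the uniform statement, which is the case $w=ab$ of the following.

**Theorem 2.1.** *Let $w$ be an antipalindrome over $\{a,b\}$ beginning with $a$, and let $\varphi(a)=w$, $\varphi(b)=\overline w$. If $v(a)\ne v(b)$, then $H_\omega$ has purely singular continuous spectrum for every $\omega\in X_\varphi$.*

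The proof has a parallel in the treatment of non-primitive substitutions by Maloney and Rust [22]. They separate expanding letters from bounded ones and single out the *tame* substitutions, in which only finitely many bounded words occur. They then use Durand's return words [14] to exchange a tame minimal substitution for a primitive one. We make the exchange in the opposite direction. A matrix that interchanges the two Thue–Morse blocks is introduced as a new bounded letter, and tameness then bounds a trace that an eigenfunction would force to diverge.

Section 3 treats general palindromic subshifts. Its main result, Theorem 3.1, rests on an identity satisfied by every solution when the centre of a palindrome returns inside that palindrome. For substitutions it gives the following.

**Corollary 3.2.** *Let $\varphi$ be a minimal substitution with arbitrarily long legal palindromes, and suppose that the potentials $v\circ\omega$ are not periodic. Then $H_\omega$ has purely singular continuous spectrum for almost every $\omega\in X_\varphi$.*

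In this generality only the generic statement [16] was available. Section 4 gives applications, including a square-free substitution and two classes of subshifts that need not be linearly recurrent.

### 1.2. Subshifts and Substitutions

Alphabets are finite, $\epsilon$ is the empty word, and $\sigma$ is the shift. The reversal of a word $u$ is written $u^R$, and $u$ is a *palindrome* if $u^R=u$. Over $\{a,b\}$, the word $\overline u$ is obtained by interchanging the two letters, and $u$ is an *antipalindrome* if $u^R=\overline u$. An antipalindrome contains each letter equally often, so it has even length.

A word is *legal* for a subshift $X$ if it occurs in an element of $X$. We call $X$ *linearly recurrent* if, for some integer $C$, each non-empty legal word $u$ occurs in every legal word of length greater than $C|u|$.

For a substitution $\varphi\colon\mathcal A\to\mathcal A^+$, the subshift $X_\varphi$ consists of the bi-infinite sequences whose subwords all occur in words $\varphi^n(c)$ with $c\in\mathcal A$. We call $\varphi$ *minimal* if $X_\varphi$ is minimal. As in [22], a word $u$ is *bounded* if the lengths $|\varphi^n(u)|$ are bounded and *expanding* otherwise, and $\varphi$ is *tame* if it has finitely many bounded legal words.

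**Theorem 1.1** (Damanik–Lenz [8]). *The subshift of a minimal substitution is linearly recurrent and uniquely ergodic.*

We also use two standard facts about a primitive substitution $\varphi$. It is minimal, and every $\omega\in X_\varphi$ is a shift of $\varphi(\eta)$ for some $\eta\in X_\varphi$. Iterating the second fact cuts $\omega$, for each $n\geq0$, into words $\varphi^n(c)$. The cuts of level $n$ refine those of level $n+1$ according to $\varphi^{n+1}(c)=\varphi^n(\varphi(c))$.

### 1.3. Operators and Cocycles

The next result reduces singular continuity to the absence of eigenvalues.

**Theorem 1.2** (Kotani [18], Last–Simon [19]). *If $X$ is a minimal subshift and the potentials $v\circ\omega$ are not periodic, then $H_\omega$ has no absolutely continuous spectrum for any $\omega\in X$.*

**Definition 1.3.** A *cocycle* $T$ assigns a matrix $T_c\in\mathrm{SL}_2(\mathbb C)$ to each letter $c$. For $u=u_1\cdots u_k$ put $T_u=T_{u_k}\cdots T_{u_1}$.

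A *solution along* a bi-infinite word $\zeta$ is a sequence $\Phi_j\in\mathbb C^2$ with $\Phi_{j+1}=T_{\zeta_j}\Phi_j$. It is *decaying* if it is non-zero and $\Phi_j\to0$ as $|j|\to\infty$.

The cocycle is *reversible* if there is a matrix $K$ with $K^2=I$ and $KT_cK=T_c^{-1}$ for every letter $c$.

A reversible cocycle satisfies
$$KT_uK=T_{u^R}^{-1}\quad\text{for every word }u. \tag{1.1}$$

The difference equation
$$\psi(j+1)+\psi(j-1)+v(\omega_j)\psi(j)=E\psi(j) \tag{1.2}$$
corresponds to
$$T_c=\begin{pmatrix}E-v(c)&-1\\1&0\end{pmatrix},\qquad \Phi_j=\begin{pmatrix}\psi(j)\\ \psi(j-1)\end{pmatrix}.$$
This cocycle is reversible, with $K$ the interchange of the two coordinates. An eigenfunction of $H_\omega$ gives a decaying solution along $\omega$.

The two lemmas below are classical. The first belongs to the theory of two-generator subgroups of $\mathrm{SL}_2$. The second is Gordon's lemma [15] in its three-block form [11]; see also [4].

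**Lemma 1.4.** *Let $T$ be a cocycle on two letters. If its two matrices have no common eigenvector, then $T$ is reversible. In all cases, $\operatorname{tr}T_u=\operatorname{tr}T_{u^R}$ for every word $u$.*

*Proof.* Call the matrices $M$ and $N$. If they have a common eigenvector, they are simultaneously triangular and the trace identity is clear.

Otherwise put $K_0=MN-NM$. By the Cayley–Hamilton theorem,
$$K_0M+MK_0=M^2N-NM^2=(\operatorname{tr}M)K_0 .$$
Thus $K_0M=M^{-1}K_0$, and likewise $K_0N=N^{-1}K_0$. The kernel of $K_0$ is therefore invariant under both matrices, so it is not a line. It is not $\mathbb C^2$ either, since commuting matrices share an eigenvector. So $K_0$ is invertible. It has trace zero, so some scalar multiple $K$ satisfies $K^2=I$. The trace identity now follows from (1.1). ∎

**Lemma 1.5.** *Let $\Phi$ be a solution along $\zeta$, and suppose that $\zeta_{j-q}\cdots\zeta_{j+2q-1}=uuu$ with $|u|=q$. Then*
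$$\max\{\|\Phi_{j-q}\|,\|\Phi_{j+q}\|,\|\Phi_{j+2q}\|\}\ge\tfrac12\|\Phi_j\|.$$

*Proof.* With $\tau=\operatorname{tr}T_u$, the Cayley–Hamilton theorem gives $\Phi_j=\tau\Phi_{j+q}-\Phi_{j+2q}$ and $\tau\Phi_j=\Phi_{j-q}+\Phi_{j+q}$. Use the first relation if $|\tau|\le1$ and the second otherwise. ∎

## 2. The Uniform Case

Throughout this section, $w=w_1\cdots w_m$ is an antipalindrome with $w_1=a$, and $\varphi$ is the primitive substitution $a\mapsto w$, $b\mapsto\overline w$. Note that $m$ is even, and that $\varphi(c)$ begins with $c$ and ends with $\overline c$.

**Theorem 2.1.** *If $v(a)\neq v(b)$, then $H_\omega$ has purely singular continuous spectrum for every $\omega\in X_\varphi$.*

We deduce this from a statement that does not use the form of the transfer matrices.

**Theorem 2.2.** *No cocycle on $\{a,b\}$ has a decaying solution along any $\omega\in X_\varphi$.*

The usual methods meet three obstacles in the Thue–Morse case. The language is overlap-free, so Lemma 1.5 never applies directly. The criterion of [16] needs exponentially long palindromes, and the sequences that have them form a null set [10]. Finally, the traces of the matrices $T_{\varphi^n(a)}$ are unbounded at a dense set of energies in the spectrum [21]. The argument below needs no information about these traces. The following example shows the recoding on which it is based.

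**Example 2.3.** In a Thue–Morse sequence, replace every letter by $e$ and insert $s$ between unequal neighbours. Both $abba$ and $baab$ become $eseese$, and the square of the substitution becomes
$$e\mapsto eseese,\qquad s\mapsto s.$$
This substitution is tame, with expanding letter $e$ and bounded letter $s$. The return words to $e$ are $x=es$ and $y=e$. Recoding by them, as in [22, Section 2], gives $x\mapsto xyxx$, $y\mapsto xyxy$, which is the square of period doubling. This is the familiar two-to-one factor of the Thue–Morse subshift. The potential does not descend to the factor, but we shall see that the cocycle does, after a bounded change of coordinates.

### 2.1. Blocks and Spacers

We regard the letter $\zeta_j$ as occupying the interval $[j,j+1]$, so that the vector $\Phi_j$ sits at the point $j$. Each occurrence of a word, even the empty word, then has a midpoint in $\frac12\mathbb Z$.

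**Definition 2.4.** A *tame hierarchy* on a bi-infinite word $\zeta$ consists of a finite set $\Sigma$ of palindromes, possibly including $\epsilon$, a sequence of palindromes $B_n$ with $|B_n|\to\infty$, and for each $n$ a factorisation
$$\zeta=\cdots B_n\,g_{-1}\,B_n\,g_0\,B_n\,g_1\,B_n\cdots,\qquad g_k\in\Sigma.$$
The factors are called *$n$-blocks* and *$n$-spacers*. An *axis* is a point that is the midpoint of an $n$-block or an $n$-spacer for infinitely many $n$.

**Proposition 2.5.** *Suppose that $\zeta$ has a tame hierarchy and that a reversible cocycle has a decaying solution along $\zeta$. Then the hierarchy has an axis.*

*Proof.* Let $T$, $K$ and $\Phi$ be the cocycle, its involution and the solution. Choose a linear functional $f$ on $\mathbb C^2$ with $f(\Phi_0)=1$.

Suppose that there is no axis. Then the distance from $0$ to the set of midpoints of $n$-blocks and $n$-spacers tends to infinity. Spacers have bounded length, so for large $n$ the origin lies in an $n$-block, occupying an interval $[-h,\ell-h]$, and
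$$h\to\infty,\qquad \ell-h\to\infty,\qquad |\ell-2h|\to\infty. \tag{2.1}$$
Here and below we suppress the dependence on $n$, and limits are taken as $n\to\infty$. Write $B=B_n=c_1\cdots c_\ell$, and let $g$ and $g'$ be the spacers on the left and right of this block.

*Reflection in the block.* For $\xi\in\mathbb C^2$ and $0\le k\le\ell$, put $\xi_k=T_{c_1\cdots c_k}\xi$. Let $\iota=KT_B$. Since $c_{k+1}=c_{\ell-k}$ and $T_cK=KT_c^{-1}$, induction on $k$ gives
$$(\iota\xi)_k=K\xi_{\ell-k}.$$
In particular $\iota^2=I$. Define a linear map $F\colon\mathbb C^2\to\mathbb C^2$ by
$$F(\xi)=\bigl(f(\xi_h),\,f(K\xi_{\ell-h})\bigr).$$
Then $F(\iota\xi)$ is $F(\xi)$ with its two entries interchanged.

Let $z=\Phi_{-h}$ be the value of the solution at the left end of the block. We have
$$F(z)=(1,\varepsilon),\qquad F(\iota z)=(\varepsilon,1),\qquad \varepsilon=f(K\Phi_{\ell-2h})\to0 .$$
For large $n$, therefore, $(z,\iota z)$ is a basis of $\mathbb C^2$. Moreover, if $F(\xi)\to0$, then the coordinates of $\xi$ in this basis tend to $0$.

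*The neighbouring blocks.* Put $R=T_{g'}T_B$ and $L=(T_gT_B)^{-1}$. Then $Rz$ and $Lz$ are the values of $\Phi$ at the left ends of the next block and the previous block. The entries of $F(Rz)$ and $F(Lz)$ have the form $f(\Phi_j)$ or $f(K\Phi_j)$, with $j\ge\ell-h$ or $j\le-h$. By (2.1) they tend to $0$.

Since $Bg'B$ is a palindrome, (1.1) gives
$$\iota R\iota=K(T_BT_{g'}T_B)K\,T_B=(T_BT_{g'}T_B)^{-1}T_B=R^{-1}.$$
In the same way $\iota L\iota=L^{-1}$. In the basis $(z,\iota z)$ the map $\iota$ interchanges the coordinates. A matrix of determinant one that is conjugated to its inverse by this interchange has opposite off-diagonal entries. So, in this basis,
$$R=\begin{pmatrix}\alpha&-\beta\\ \beta&\delta\end{pmatrix},\qquad L=\begin{pmatrix}\alpha'&-\beta'\\ \beta'&\delta'\end{pmatrix},\qquad \alpha\delta+\beta^2=\alpha'\delta'+\beta'^2=1 .$$
The first columns are the coordinates of $Rz$ and $Lz$, so $\alpha,\beta,\alpha',\beta'\to0$. Hence $|\delta|,|\delta'|\to\infty$, and
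$$|\operatorname{tr}(LR)|=|\alpha\alpha'-2\beta\beta'+\delta\delta'|\to\infty .$$

On the other hand, $LR=T_B^{-1}T_g^{-1}T_{g'}T_B$. Its trace is $\operatorname{tr}(T_g^{-1}T_{g'})$, which takes finitely many values because $\Sigma$ is finite. This is a contradiction. ∎

### 2.2. A New Letter

For a finite or bi-infinite word $u$ over $\{a,b\}$, let $\Delta(u)$ be the word over $\{e,s\}$ obtained as in Example 2.3: every letter becomes $e$, and $s$ is inserted between unequal neighbours. We now attach a matrix to the letter $s$.

**Lemma 2.6.** *Let $M,N\in\mathrm{SL}_2(\mathbb C)$ have equal traces and no common eigenvector. There is $S\in\mathrm{SL}_2(\mathbb C)$ with $S^{-1}=-S$ and $N=SMS^{-1}$. The cocycle $e\mapsto M$, $s\mapsto S$ is reversible.*

*Proof.* Let $\tau$ be the common trace and put $S_0=M+N-\tau I=M-N^{-1}$. The Cayley–Hamilton theorem gives
$$S_0M=NM-I=NS_0,\qquad S_0N=MN-I=MS_0 .$$
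The kernel of $S_0$ is invariant under $M$ and $N$, so it is not a line. Also $S_0\ne0$, since otherwise $N=M^{-1}$. Hence a scalar multiple $S$ of $S_0$ has determinant one, and $N=SMS^{-1}$. As $\operatorname{tr}S=0$, we have $S^{-1}=-S$.

A common eigenvector of $M$ and $S$ would also be an eigenvector of $N$. So there is none, and Lemma 1.4 gives reversibility. ∎

**Lemma 2.7.** *Suppose that a cocycle $T$ has a decaying solution along some $\omega\in X_\varphi$. Then a reversible cocycle on $\{e,s\}$ has a decaying solution along $\Delta(\eta)$ for some $\eta\in X_\varphi$.*

*Proof.* Let $\Phi$ be the solution. After a shift, $\omega=\varphi(\eta)$ with $\eta\in X_\varphi$. Put $M=T_w$ and $N=T_{\overline w}$. Since $\overline w=w^R$, Lemma 1.4 shows that $\operatorname{tr}M=\operatorname{tr}N$. The sequence $\Psi_k=\Phi_{mk}$ is a decaying solution along $\eta$ for the cocycle $a\mapsto M$, $b\mapsto N$.

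Suppose first that $M$ and $N$ have a common eigenvector, and choose a basis in which both are upper triangular. The words $w$ and $\overline w$ have the same letter counts, so the products of $M$ and $N$ along them have the same diagonal $(\kappa,\kappa^{-1})$. Sample $\Psi$ at the successive level-one cuts of $\eta$. The second coordinates form a two-sided geometric sequence with ratio $\kappa^{-1}$. They tend to zero in both directions, so they vanish. The first coordinates then form a geometric sequence with ratio $\kappa$, and vanish too. This is impossible, as $\Psi$ is non-zero.

So Lemma 2.6 applies and provides $S$. Put
$$\Psi'_k=\begin{cases}\Psi_k&\text{if }\eta_k=a,\\ S^{-1}\Psi_k&\text{if }\eta_k=b.\end{cases}$$
Then $M\Psi'_k$ equals $\Psi_{k+1}$ if $\eta_k=a$, and equals $S^{-1}\Psi_{k+1}$ if $\eta_k=b$. Using $S^{-1}=-S$, we get
$$\Psi'_{k+1}=\begin{cases}M\Psi'_k&\text{if }\eta_{k+1}=\eta_k,\\ \pm SM\Psi'_k&\text{if }\eta_{k+1}\ne\eta_k.\end{cases}$$

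For the cocycle $e\mapsto M$, $s\mapsto S$, take the solution along $\Delta(\eta)$ that equals $\Psi'_0$ just before the letter $e$ coming from $\eta_0$. It equals $\pm\Psi'_k$ just before the letter $e$ coming from $\eta_k$, and $\pm M\Psi'_k$ just after it. These are all of its values, so it is decaying. ∎

### 2.3. The Hierarchy and its Axis

**Lemma 2.8.** *For every $\eta\in X_\varphi$, the word $\zeta=\Delta(\eta)$ has a tame hierarchy. If this hierarchy has an axis, then there is an index $j$ such that $\zeta_{j-q}\cdots\zeta_{j+2q-1}$ is a cube for infinitely many $q$.*

*Proof.* We have $\varphi(\overline u)=\overline{\varphi(u)}$ and $\varphi(u)^R=\overline{\varphi(u^R)}$. Hence $\varphi^n(b)=\overline{\varphi^n(a)}$, and the reversal of $\varphi^n(a)$ is either $\varphi^n(a)$ or $\varphi^n(b)$. Also $\Delta(\overline u)=\Delta(u)$ and $\Delta(u^R)=\Delta(u)^R$. It follows that
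$$B_n:=\Delta(\varphi^n(a))=\Delta(\varphi^n(b))$$
is a palindrome. The level-$n$ cuts of $\eta$ factorise $\zeta$ into copies of $B_n$ and spacers from $\Sigma=\{\epsilon,s\}$, with one spacer for each cut. This is a tame hierarchy.

Each $(n+1)$-block splits into $n$-blocks and $n$-spacers as
$$B_{n+1}=B_n\,g_{n,1}\,B_n\,g_{n,2}\cdots g_{n,m-1}\,B_n .$$
The word $\varphi^n(c)$ begins with $c$. It ends with $c$ for even $n$ and with $\overline c$ for odd $n$. Thus $g_{n,i}=s$ exactly when $n$ is even and $w_i\ne w_{i+1}$, or $n$ is odd and $w_i=w_{i+1}$. Since $w$ is an antipalindrome, we obtain
$$g_{n,i}=g_{n,m-i},\qquad g_{n+1,i}\neq g_{n,i}. \tag{2.2}$$

As $m$ is even, the first relation shows that the midpoint of an $(n+1)$-block is the midpoint of an $n$-spacer. An axis is therefore the midpoint of an $n$-spacer for infinitely many $n$. Different positions between letters of $\eta$ give spacers with different midpoints. So one such position is a cut of infinitely many levels, and hence of all levels. Let $g\in\Sigma$ be its spacer, and let $j$ be the left end of that spacer in $\zeta$.

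For each $n$, this spacer lies between two $(n+1)$-blocks. With a dot at the point $j$, the word $\zeta$ therefore reads
$$\cdots g_{n,m-1}B_n\;\boldsymbol{\cdot}\;gB_n\;g_{n,1}B_n\cdots .$$
By (2.2), for every second $n$ we have $g_{n,1}=g_{n,m-1}=g$. For these $n$ the displayed word is the cube $(gB_n)^3$, and we take $q=|gB_n|$. ∎

*Proof of Theorem 2.2.* Suppose that a decaying solution exists. By Lemma 2.7, a reversible cocycle has a decaying solution $\Phi$ along some $\zeta=\Delta(\eta)$. By Proposition 2.5, the hierarchy of Lemma 2.8 has an axis. So Lemma 1.5 applies with a fixed $j$ and arbitrarily large $q$. Letting $q\to\infty$ gives $\Phi_j=0$, a contradiction. ∎

*Proof of Theorem 2.1.* Theorem 2.2 excludes eigenvalues. By Theorem 1.2, it remains to check that the minimal subshift $X_\varphi$ is not a periodic orbit. The word $ab$ occurs in $w$, and $bb$ occurs in $\varphi(ab)$. Applying $\varphi^{2n}$ to these two words shows that both $a\varphi^{2n}(b)$ and $b\varphi^{2n}(b)$ are legal for every $n$. In a periodic orbit, a sufficiently long word determines the preceding letter. ∎

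## 3. The Almost Sure Case

We now allow any finite alphabet.

**Theorem 3.1.** *Let $X$ be a subshift satisfying one of the following conditions.*

1. *$X$ is linearly recurrent and has arbitrarily long legal palindromes.*
2. *There is an integer $C$ such that, for all $n\ge1$, there are at most $C$ legal palindromes of length $n$, and every legal word of length at least $Cn$ contains a palindrome of length at least $n$.*

*Then there is a shift-invariant Borel set $X_0\subset X$, of full measure for every invariant probability measure, such that $H_\omega$ has no eigenvalues for any $\omega\in X_0$ and any $v\colon\mathcal A\to\mathbb R$.*

Together with Theorems 1.1 and 1.2, this gives the corollary announced in Section 1.1.

**Corollary 3.2.** *Let $\varphi$ be a minimal substitution with arbitrarily long legal palindromes, and suppose that the potentials $v\circ\omega$ are not periodic. Then $H_\omega$ has purely singular continuous spectrum for almost every $\omega\in X_\varphi$.*

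The earlier almost sure criterion for substitutions [4, 8] uses Lemma 1.5 and requires a repetition of exponent greater than three. The palindromic criterion of Jitomirskaya–Simon [17] and Hof–Knill–Simon [16] studies the Wronskian of a solution and its mirror image. It then propagates an error through the transfer matrices, which is why it needs exponentially long palindromes. We use the same pair of solutions, but replace the error estimate by an exact identity.

### 3.1. An Identity for Solutions

**Lemma 3.3.** *Let $p<q$ and $t\ge1$ be integers. Suppose that $\omega_{p-t}\cdots\omega_{q+t}$ is a palindrome and that $\omega_{j+t}=\omega_j$ for $p\le j\le q$. Then every solution of (1.2) satisfies*
$$\psi(p)^2-\psi(q)^2=\psi(p-t)\psi(p+t)-\psi(q-t)\psi(q+t). \tag{3.1}$$

*Proof.* By symmetry, $\tilde\psi(j)=\psi(p+q-j)$ satisfies (1.2) at every $j\in[p-t,q+t]$. Put
$$D(i,j)=\psi(i)\tilde\psi(j)-\psi(j)\tilde\psi(i).$$
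The Wronskian $D(i,i+1)$ is constant on this interval, so $D(p,p+1)=D(p+t,p+t+1)$.

Consider the functions $j\mapsto D(p,j)$ and $j\mapsto D(p+t,j+t)$. Both satisfy (1.2) for $p\le j\le q$, the second because $\omega_{j+t}=\omega_j$ there. Both vanish at $j=p$, and they agree at $j=p+1$. Hence they agree at $j=q$. The equation $D(p,q)=D(p+t,q+t)$ is (3.1). ∎

### 3.2. Returning Palindromes

**Definition 3.4.** Let $r\geq 1$. An *$r$-returning palindrome* is a word $U^RPU$ in which $P$ is a palindrome of length at least $4r$ that occurs in $U$. The displayed occurrence of $P$ is its *core*.

Thus the return word to $P$ that starts at the core is completed inside the palindrome.

**Lemma 3.5.** *Under either condition of Theorem 3.1 there is an integer $\Lambda$ such that, for every $r\ge1$, each legal word of length $\Lambda r$ contains an $r$-returning palindrome.*

*Proof.* Assume (1), with recurrence constant $C$. By trimming a long legal palindrome equally at both ends, we obtain a legal palindrome $W=U^RPU$ with $|P|\in\{4r,4r+1\}$ and $|U|=C|P|+1$. Then $P$ occurs in $U$. Every legal word longer than $C|W|$ contains $W$, and $|W|\le(10C+7)r$.

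Assume (2). Call a palindrome *short* if its length is $4r$ or $4r+1$. There are at most $2C$ legal short palindromes. For $k\ge-1$ put $\ell_k=5r(3C)^{k+1}$. We prove the following by induction on $k\ge0$: a legal word of length at least $\ell_k$ that contains at most $k$ distinct short palindromes contains an $r$-returning palindrome.

Any legal word $u$ of length at least $\ell_k$ contains a palindrome of length at least $3\ell_{k-1}$. Write this palindrome as $U^RPU$ with $P$ short. Since $|P|\le5r\le\ell_{k-1}$, we have $|U|\ge\ell_{k-1}$. In particular $u$ contains a short palindrome, so the case $k=0$ is vacuous.

Now let $k\ge1$, and suppose that $u$ contains at most $k$ distinct short palindromes. If $P$ occurs in $U$, we are done. Otherwise $U$ contains at most $k-1$ of them, and the inductive hypothesis applies to $U$.

Taking $k=2C$ proves the lemma. ∎

*Proof of Theorem 3.1.* Let $G_r$ be the set of $\omega\in X$ containing an $r$-returning palindrome whose core starts at an index $i$ with $-r<i\le0$. This set is open. Put
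$$G=\bigcap_{n\geq1}\bigcup_{r\ge n}G_r,\qquad X_0=\bigcup_{k\in\mathbb Z}\sigma^kG .$$

*Absence of eigenvalues.* Let $\omega\in G$, and let $\psi\in\ell^2(\mathbb Z)$ solve (1.2). Fix $p\in\{0,1\}$. Take $r$ with $\omega\in G_r$, and let the core be $\omega_i\cdots\omega_{i'}$. The core occurs again inside the palindrome, shifted to the right by some $t\ge4r$.

Put $q=i+i'-p$. Then $[p,q]$ is a central subinterval of $[i,i']$, with $q-p\ge2r-1$. The hypotheses of Lemma 3.3 hold, and so
$$|\psi(p)|^2\le|\psi(q)|^2+\|\psi\|_\infty\bigl(|\psi(p+t)|+|\psi(q+t)|\bigr).$$
We may take $r$ arbitrarily large, and then the right-hand side tends to $0$. Thus $\psi(0)=\psi(1)=0$, so $\psi=0$. Shifting $\omega$ gives a unitarily equivalent operator, so $H_\omega$ has no eigenvalues for any $\omega\in X_0$.

*Full measure.* Let $\omega\in X$ be arbitrary. By Lemma 3.5, it contains an $r$-returning palindrome whose core starts at some $i\in[0,\Lambda r)$. Then $\sigma^k\omega\in G_r$ for $i\le k<i+r$. Hence
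$$\sum_{0\le k<(\Lambda+1)r}\mathbf 1_{G_r}(\sigma^k\omega)\ge r .$$
Integrating against an invariant probability measure $\mu$ gives $\mu(G_r)\ge1/(\Lambda+1)$ for every $r$. Therefore
$$\mu(X_0)\ge\mu(G)\ge\frac1{\Lambda+1}.$$
This holds for every invariant $\mu$. If $\mu(X_0)<1$, then the normalised restriction of $\mu$ to $X\setminus X_0$ would be an invariant probability measure violating the bound. So $\mu(X_0)=1$. ∎

## 4. Examples and Applications

**Example 4.1.** Theorem 2.1 covers all the substitutions $a\mapsto a^kb^k$, $b\mapsto b^ka^k$. In the Thue–Morse case $k=1$, put $x=E-v(a)$ and $y=E-v(b)$. The matrices of Lemma 2.6 are
$$M=\begin{pmatrix}xy-1&-y\\ x&-1\end{pmatrix},\qquad N=\begin{pmatrix}xy-1&-x\\ y&-1\end{pmatrix},\qquad S_0=\begin{pmatrix}xy&-x-y\\ x+y&-xy\end{pmatrix}.$$

Since Theorem 2.2 allows arbitrary matrices, it also applies to the Jacobi and continuum models.

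**Corollary 4.2.** *Let $\varphi$ be as in Section 2 and let $\omega\in X_\varphi$. The following operators have no eigenvalues.*

1. *The Jacobi operator given by $\rho(\omega_j)\psi(j+1)+\rho(\omega_{j-1})\psi(j-1)+v(\omega_j)\psi(j)$, for any $\rho\colon\{a,b\}\to(0,\infty)$ and any $v$.*
2. *The operator $-d^2/dx^2+V$ on $L^2(\mathbb R)$, where $V$ is formed by concatenating, in the order given by $\omega$, two bounded measurable real functions defined on finite intervals.*

*Proof.* In (1), an eigenfunction gives the decaying solution $\Phi_j=(\psi(j),\rho(\omega_{j-1})\psi(j-1))$ for the cocycle
$$T_c=\frac1{\rho(c)}\begin{pmatrix}E-v(c)&-1\\ \rho(c)^2&0\end{pmatrix}.$$
In (2), an eigenfunction lies in $H^2(\mathbb R)$, so $\psi$ and $\psi'$ tend to zero at $\pm\infty$. Their values at the junctions form a decaying solution for the transfer matrices of the two pieces. Both cases contradict Theorem 2.2. ∎

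Proposition 2.5 also applies directly to non-primitive substitutions. Generic and almost sure results for substitutions with a fixed letter appear in [8, 23]. In the palindromic case, the exceptional set consists of finitely many orbits.

**Corollary 4.3.** *Let $\theta(a)=ab^{k_1}a\cdots ab^{k_d}a$ be a palindrome, with $d\geq1$, and let $\theta(b)=b$. Outside a set of at most $d+1$ shift orbits of $X_\theta$, independent of $v$, the operator $H_\omega$ has no eigenvalues.*

*Proof.* The words $B_n=\theta^n(a)$ are palindromes, and $B_{n+1}=B_nb^{k_1}B_n\cdots b^{k_d}B_n$. Every legal word lies in $B_{n'}$ for all large $n'$. For fixed $n$, the factorisations of the words $B_{n'}$ into copies of $B_n$ and spacers $b^{k_i}$ induce factorisations of arbitrarily long central subwords of $\omega$. By compactness, $\omega$ itself has such a factorisation. This gives a tame hierarchy.

If $H_\omega$ has an eigenvalue, Proposition 2.5 provides an axis. Then $\omega$ is a limit of words $B_nb^{k_i}B_n$ with $i$ fixed, or of words $B_n$, centred at that axis. Since $B_n$ is both a prefix and a suffix of $B_{n+1}$, the first alternative gives at most one orbit for each $i$. In the second, $B_{n+1}$ has $B_n$ at its centre if $d$ is even, which gives one further orbit. If $d$ is odd, it has a word $B_nb^{k_i}B_n$ at its centre, which gives no new orbit. ∎

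**Example 4.4.** Leech's substitution
$$a\mapsto abcbacbcabcba,\qquad b\mapsto bcacbacabcacb,\qquad c\mapsto cabacbabcabac$$
is primitive, and its language is square-free [20]. For injective $v$, neither the two-block nor the three-block form of Gordon's lemma can be applied to any of its potentials. Each image is a palindrome, and hence so is each iterated image. By Corollary 3.2, the spectrum is almost surely purely singular continuous.

Our last application uses condition (2) of Theorem 3.1. Almost sure results were previously obtained for Arnoux–Rauzy subshifts containing suitable powers [9], and for interval exchanges with Lebesgue-typical lengths [3]. An exchange of $d$ intervals is *symmetric* if it reverses their order.

**Corollary 4.5.** *Let $X$ be an Arnoux–Rauzy subshift, or the natural coding of a symmetric interval exchange satisfying Keane's condition, on $d\ge2$ letters. For every injective $v$ and every invariant probability measure, $H_\omega$ almost surely has purely singular continuous spectrum.*

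*Proof.* Let $\operatorname{fac}(n)$ and $\operatorname{pal}(n)$ count the legal words and the legal palindromes of length $n$. In both cases $X$ is minimal and aperiodic, its language is closed under reversal, and $\operatorname{fac}(n)=(d-1)n+1$.

By [2], for an infinite word whose language is closed under reversal, the following are equivalent:

- every subword $u$ contains $|u|$ distinct non-empty palindromes;
- $\operatorname{pal}(n)+\operatorname{pal}(n+1)=\operatorname{fac}(n+1)-\operatorname{fac}(n)+2$ for all $n$.

The first property holds for Arnoux–Rauzy words [13], and the second for symmetric interval exchanges [1]. So both hold for $X$.

The second gives $\operatorname{pal}(n)\le d+1$. The first then shows that every legal word of length at least $(d+1)n$ contains a palindrome of length at least $n$. Now apply Theorems 3.1 and 1.2. ∎

### 4.1. Discussion

Both arguments depend on reflection symmetry, so they say nothing about subshifts with only finitely many palindromes, such as the Rudin–Shapiro subshift. Among palindromic substitutions, the uniform argument needs a single type of block at each level, and the remaining cases are covered only up to a null set.

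**Question 4.6.** For which minimal palindromic substitutions do the sequences $\omega$ such that $H_\omega$ has an eigenvalue form a finite union of orbits?

**Question 4.7.** Does uniform absence of eigenvalues hold on the Thue–Morse subshift when the potential at $j$ depends on a finite window of $\omega$ around $j$?
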